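\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Convolution operators associated to surfaces]{Estimates for convolution operators associated to surfaces in $\R^3$: a geometric criterion for the $L^p$-improving range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an arbitrary smooth surface in $\R^3$. We determine, up to its boundary, the range of exponents for which convolution with the surface measure of $S$ is locally bounded from $L^p$ to $L^q$: it is decided by testing on ellipsoids. This is the counterpart, for the $L^p$-improving problem, of the criterion proposed by Buschenhenke, Ikromov and M\"uller for maximal averages. To our knowledge, the full range was known only for special classes, such as convex surfaces of finite line type and graphs of mixed homogeneous polynomials.

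The criterion follows from an inverse theorem, by which any pair of test sets can be traded for one ellipsoid. We deduce that Oberlin's condition determines the critical $L^p\to L^{p'}$ exponent of every smooth surface, and that the type set of a compact analytic surface is, up to its boundary, a rational polygon.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth surface in $\R^3$ with surface measure $\sigma$, let $U\subset S$ be open and relatively compact, and let $\mu$ be the restriction of $\sigma$ to $U$. We ask for which exponents the convolution $\mu*f(x)=\int f(x-y)\,d\mu(y)$ satisfies
\begin{equation}\label{est}
\|\mu*f\|_q\le C\|f\|_p .
\end{equation}
The set of these points $(1/p,1/q)$ is the \emph{type set} $\T(U)$. The question is local, so for $x^0\in S$ we let $\T(x^0)$ be the union of the sets $\T(U)$ over all neighborhoods $U$ of $x^0$.

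A type set is convex, contains the diagonal $p=q$, and has no points with $p>q$ or with $p<q=\infty$. By duality it is symmetric about the line $1/p+1/q=1$. It is therefore enough to consider the region
\begin{equation}\label{region}
1\le p<q<\infty,\qquad 1/p+1/q\ge1 .
\end{equation}
The following is known.
\begin{itemize}
\item If the Gaussian curvature does not vanish, the type set is the closed triangle with vertices $(0,0)$, $(1,1)$, $(3/4,1/4)$ (Littman \cite{Li}). For degenerate surfaces, estimates at the third vertex with curvature weights are due to Oberlin \cite{Ob} and Gressman \cite{Gr1}.
\item Convex surfaces of finite line type were treated by Iosevich, Sawyer and Seeger \cite{ISS}, and model surfaces by Ferreyra, Godoy and Urciuolo \cite{FGU}.
\item For graphs of mixed homogeneous polynomials, partial results of Dendrinos and Zimmermann \cite{DZ} were completed by Schwend \cite{Sch}, who proposed this class as a model for the general analytic case.
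\item Gressman \cite{Gr2} has given a testing condition for algebraic Radon transforms, for exponents on a critical scaling line.
\end{itemize}
For averages over curves the problem was solved, up to endpoints, by Tao and Wright \cite{TW}. We know of no such answer for general surfaces in $\R^3$, even analytic ones. The purpose of this article is to give one.

\subsection{A geometric condition}
Buschenhenke, Ikromov and M\"uller \cite{BIM} studied the maximal operator over dilates of $S$. They found that its $L^p$ range is influenced by the contact of $S$ with thickened lines, besides balls and slabs. This led them to slide an arbitrary ellipsoid along the surface and to integrate a power of the area it cuts out. They conjectured that this test gives the critical exponent, and verified this for analytic surfaces outside an exceptional class.

We show that the same idea settles \eqref{est}. All ellipsoids will be centered at the origin. Our condition is
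\begin{equation}\label{test}
\int\mu(x+T)^{q-1}\,d\mu(x)\le C\,|T|^{q/p-1}\qquad\text{for all ellipsoids }T .
\end{equation}

\begin{thm}\label{main}
Let $S$ be any smooth surface, and assume \eqref{region}.

\emph{(a)} The estimate \eqref{est} implies \eqref{test}.

\emph{(b)} Assume \eqref{test}, and let $\chi\in C_0^\infty(U)$. Then convolution with $\chi\sigma$ is bounded from $L^{p_1}$ to $L^{q_1}$ whenever $(1/p_1,1/q_1)$ is interior to the triangle with vertices $(0,0)$, $(1,1)$, $(1/p,1/q)$.

Thus, within \eqref{region}, the set $\T(x^0)$ has the same closure as the set of exponents for which \eqref{test} holds near $x^0$.
\end{thm}

We make no claim about boundary points of the type set.

\subsection{An inverse theorem and two consequences}
We say that $U$ is of \emph{finite type} if it has finite order of contact with each of its tangent planes.

\begin{thm}\label{inverse}
Let $U$ be of finite type, $0\le\chi\in C_0^\infty(U)$ and $\ve>0$. There are $c,C>0$ with the following property. Let $0<|E|\le|F|<\infty$, suppose that $I:=\langle(\chi\sigma)*1_E,1_F\rangle>0$, and put $\alpha=I/|F|$, $\beta=I/|E|$. Then there are ellipsoids $T$ and $T_0$ with
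\begin{align}
|T|&\le C|E|, & \mu\{x:\mu(x+T)\ge c\,\alpha^{1+\ve}\}&\ge c\,\alpha^\ve\beta,\label{inv1}\\
|T_0|&\le C(|E||F|)^{1/2}, & \sup_x\mu(x+T_0)&\ge c\,\alpha^\ve(\alpha\beta)^{1/2}.\label{inv2}
\end{align}
\end{thm}

The set $E$ itself need not resemble a convex body. Already for the paraboloid there are quasi-extremal sets which are curved \cite{Ch2}.

On the line $q=p'$ the test can be simplified. Let $a(x^0)$ be the supremum of all $a\ge0$ for which Oberlin's condition \cite{Ob}
\begin{equation}\label{oberlin}
\mu(x+T)\le C|T|^a\qquad\text{for all }x\in\R^3\text{ and all ellipsoids }T
\end{equation}
holds on some neighborhood $U$ of $x^0$.

\begin{cor}\label{dual}
For every smooth surface,
$$\sup\{1/p-1/p':(1/p,1/p')\in\T(x^0)\}=a(x^0).$$
\end{cor}

\begin{cor}\label{polygon}
If $S$ is a compact real analytic surface without boundary, then the closure of $\T(S)$ is a convex polygon with rational vertices.
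\end{cor}

\subsection{Organization of the paper and outline of the proofs}
Section \ref{nec} contains the necessary conditions and Section \ref{aux} some auxiliary results. Sections \ref{first} to \ref{concl} prove Theorem \ref{inverse}, and Section \ref{last} deduces the other statements.

As in \cite{BIM}, we pass to a thin strip around a curve on which the relevant curvature quantities have constant size. Here, however, three of the four quantities depend on the strip itself, so that a resolution algorithm would keep producing new functions to resolve. In Section \ref{first} we instead select the strip by an extremal property. This is a variant of Wolff's two-ends reduction, which is also used in \cite{TW}.

In Section \ref{lower}, each of the four quantities gives a lower bound for $|E|$. These bounds correspond to the points $(2/3,1/3)$, $(2/3,1/2)$, $(3/4,1/4)$ and $(5/6,1/2)$. Their proofs use Christ's method of refinements and inflation \cite{Ch1,Ch2}, which is also the method of \cite{Ob,Sch}, and a known estimate for curves. The main point comes in Section \ref{body}: \emph{there are no further obstructions}. We construct a convex body whose volume matches the largest of the four bounds, using a partial Legendre transform as in \cite{BIM}.

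\medskip
\noindent{\bf Conventions.} We write $R=[-1,1]^2$, with points $z=(s,v)$. On $R$ we use Lebesgue measure normalized to mass one, and $\|\cdot\|$ is the supremum norm. Subscripts $s,v$ denote derivatives. Constants implied by $\lesssim$ and $\sim$ may depend on $\ve$, on the degrees of the polynomials involved and on the fixed data $U,\chi,p,q$. They never depend on coefficients of polynomials or on $E,F$.

\section{Necessary conditions}\label{nec}

For $y\in T$ we have $\mu*1_{2T}(x+y)\ge\mu(x+T)$. Therefore
\begin{align*}
\|\mu*1_{2T}\|_q^q&=\int\!\!\int_{2T}\big(\mu*1_{2T}(x+y)\big)^{q-1}dy\,d\mu(x)\\
&\ge|T|\int\mu(x+T)^{q-1}d\mu(x),
\end{align*}
which proves Theorem \ref{main} (a).

Next, $\mu(x+2T)\ge\mu(x_0+T)$ for all $x\in x_0+T$. So \eqref{test}, applied to $2T$, implies \eqref{oberlin} with $a=1/p-1/q$.

Finally, \eqref{oberlin} with $a>0$ forces $U$ to be of finite type. Indeed, at a point of infinite order of contact, ellipsoids with semi-axes $r,r,r^N$ would give $r^2\lesssim r^{(N+2)a}$ as $r\to0$, for every $N$.

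\section{Auxiliary results}\label{aux}

We use the following facts about polynomials $f$ of bounded degree on $R$. We have $\|\nabla f\|\lesssim\|f\|\lesssim\sup_{R/2}|f|$, and the area of $\{|f|<c\|f\|\}$ tends to $0$ with $c$, uniformly in $f$. For a polynomial map $\Psi:\R^m\to\R^m$ of bounded degree, B\'ezout's theorem and the area formula give
\begin{equation}\label{bezout}
\int_Z|\det D\Psi|\lesssim|\Psi(Z)| .
\end{equation}

We also need a theorem of Dendrinos, Laghi and Wright \cite{DLW} (see also \cite{Sto}). If $\gamma:\R\to\R^3$ is a polynomial curve, then
\begin{equation}\label{curve}
f\mapsto\int f(\cdot-\gamma(s))\,|\det(\gamma',\gamma'',\gamma''')(s)|^{1/6}\,ds
\end{equation}
is bounded from $L^2$ to $L^3$, and dually from $L^{3/2}$ to $L^2$. The norm is bounded in terms of the degree of $\gamma$ alone.

A \emph{strip of degree $k$} is a set $\{(u_1,u_2):u_1\in J,\ |u_2-\psi(u_1)|\le\de\}$, where $J$ is a compact interval, $\de>0$ and $\psi$ is a polynomial of degree at most $k$.

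\begin{lemma}\label{broad}
Let $0<\ve<1/2$ and $k>2/\ve$. Let $\W$ be a probability measure on $R$ with $\W(\Sigma)\le C_0|\Sigma|^\ve$ for all strips $\Sigma$ of degree $k$. For each $m$ there is $c=c(m,k,\ve,C_0)>0$ such that
$$\W\{|f|<c\|f\|\}\le1/20$$
for all polynomials $f$ of degree at most $m$.
\end{lemma}

\begin{proof}
We use cell decomposition for semialgebraic sets, with uniform bounds \cite{vdD}. The approximation step is in the spirit of Yomdin's parametrizations.

Given $0<\eta<1$, choose $c$ so that $Z=\{|f|<c\|f\|\}$ has area at most $\eta^2$. The $s$ for which the slice of $Z$ is longer than $\eta$ form $O(1)$ intervals of total length $O(\eta)$. The rest of $Z$ is covered by $O(1)$ sets $\{s\in J,\ |v-r(s)|\le\eta\}$, where $r:J\to[-1,1]$ is semialgebraic of bounded complexity. After removing $O(1)$ points we may assume that $r\in C^k$.

Put $\eta_1=\eta^{1/(2k)}$ and let $j<k$. The set where $|r^{(j)}|\le\eta_1^{-j}$ consists of $O(1)$ intervals on which $r^{(j)}$ is monotone. The variation of $r^{(j)}$ there is $O(\eta_1^{-j})$, so $|r^{(j+1)}|>\eta_1^{-j-1}$ only on a part of length $O(\eta_1)$. By induction, $|r^{(k)}|\le\eta^{-1/2}$ outside $O(1)$ intervals of length $O(\eta_1)$.

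Cut the remaining intervals into $O(\eta^{-1/k})$ pieces of length at most $\eta^{1/k}$. On each piece, $r$ is within $\eta^{1/2}$ of a Taylor polynomial of degree $k-1$. So $Z$ is covered by $O(1)$ strips of area $O(\eta_1)$ and $O(\eta^{-1/k})$ strips of area $O(\eta^{1/2})$. Hence $\W(Z)\lesssim\eta_1^\ve+\eta^{\ve/2-1/k}$, which tends to $0$ with $\eta$.
\end{proof}

The next lemma is a variant of the determinant inequalities in \cite{Ch2,Ob}.

\begin{lemma}\label{gauss}
Let $G:R\to\R^2$ be a polynomial map of bounded degree such that $|\det(G_s,G_v)|\ge a$ and $|\det(G_s,G_{ss})|\ge b$ on $R$. If $\Om\subset R$ has measure $L>0$ and $\xi_0\in\R^2$, then
$$\iint_{\Om^2}|\det(G(z')-\xi_0,G(z'')-\xi_0)|\,dz'dz''\gtrsim aL^3+bL^5 .$$
\end{lemma}

\begin{proof}
Assume that $\xi_0=0$, and write the integral as $L^2m$. If $m=0$, then $G$ maps $R$ into a line and $a=b=0$. Otherwise put
$$\mathcal N(\xi)=L^{-1}\int_\Om|\det(\xi,G(z))|\,dz,\qquad K=\{\mathcal N\le2m\}.$$
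The set $K$ is convex and symmetric, and $\Om'=\Om\cap G^{-1}(K)$ has measure at least $L/2$. Average the identity
$$\det(\xi,\xi')\det(\eta,\eta')=\det(\xi,\eta)\det(\xi',\eta')-\det(\xi,\eta')\det(\xi',\eta)$$
in absolute value over $\eta=G(z')$, $\eta'=G(z'')$. This gives $|\det(\xi,\xi')|\le8m$ for $\xi,\xi'\in K$, whence $|K|\lesssim m$. By \eqref{bezout}, $aL\lesssim m$.

After a linear map of determinant one, $K$ lies in a disc of radius $O(m^{1/2})$. Fix $v$ so that the slice $J$ of $\Om'$ has length $\gtrsim L$. Each component of $G(\cdot,v)$ is monotone on $O(1)$ intervals, so $\int_J|G_s|\,ds\lesssim m^{1/2}$. The total turning of the tangent, $\int|\det(G_s,G_{ss})||G_s|^{-2}ds$, is $O(1)$, since the degree is bounded. H\"older's inequality gives
$$b^{1/3}L\lesssim\int_J|\det(G_s,G_{ss})|^{1/3}ds\lesssim m^{1/3},$$
that is, $bL^3\lesssim m$.
\end{proof}

\section{First steps in the proof of Theorem \ref{inverse}}\label{first}

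We begin with polynomial surfaces.

\begin{prop}\label{poly}
Let $\phi$ be a polynomial, $Q\subset\R^2$ an axis-parallel square of side at most $1$, and $0<\ve<1/2$. Let $\mu$ be the image of Lebesgue measure on $3Q$ under $u\mapsto(u,\phi(u))$. For $0<|E|\le|F|<\infty$ put
$$w(u)=|F\cap(E+(u,\phi(u)))|,\quad I=\int_Qw,\quad\alpha=\frac I{|F|},\quad\beta=\frac I{|E|},$$
and assume that $I>0$. Then there are symmetric convex bodies $T,T_0$ and a number $\theta\gtrsim\beta^{2\ve}$ such that
\begin{align*}
|T|&\lesssim|E|, & \mu\{x:\mu(x+T)\ge\theta\alpha\}&\ge\theta\beta,\\
|T_0|&\lesssim(|E||F|)^{1/2}, & \mu(x+T_0)&\ge\theta(\alpha\beta)^{1/2}\ \text{ for some }x\in\operatorname{supp}\mu .
\end{align*}
\end{prop}

\subsection{Normalized strips}
For a map $\Ga:R\to\R^3$ put $n=\Ga_s\times\Ga_v$ and
\begin{align*}
D_1&=\det(\Ga_s,\Ga_{ss},\Ga_v), & D_2&=\det(\Ga_s,\Ga_{ss},\Ga_{sss}),\\
D_3&=\det(n,n_s,n_v), & D_4&=\det(n,n_s,n_{ss}).
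\end{align*}
These measure the normal curvature and the torsion of the curves $v=\mathrm{const}$, the Gaussian curvature, and the bending of the Gauss images of these curves. An affine map of $\R^3$ with determinant $J$ multiplies $D_1,D_2$ by $J$ and $D_3,D_4$ by $J^2$.

We call $\Ga$ a \emph{normalized strip} if
$$\Ga(z)=(u(z),\phi(u(z))),\qquad u(s,v)=(s,\psi(s)+\de v),$$
where $\phi,\psi$ are polynomials of bounded degree, $0<\de\le1$, $\psi(0)=\psi'(0)=0$ and $|\psi''|\sim1$ on $[-1,1]$. It is \emph{regular} if $|D_i|\sim\|D_i\|$ on $R$ for $i=1,\dots,4$. Consider the inequalities
\begin{equation}\label{four}
\begin{aligned}
\|D_1\|\,l^2L&\le V, &\qquad \|D_2\|\,l^3L^3&\le V,\\
\|D_3\|\,l^3L&\le V^2, & \|D_4\|\,l^3L^3&\le V^2 .
\end{aligned}
\end{equation}

\begin{prop}\label{lowerprop}
Let $\Ga$ be a regular normalized strip, and suppose that
$$\int_R|F\cap(E+\Ga(z))|\,dz=l\,|F|=L\,|E|>0 .$$
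Then \eqref{four} holds with $V=C|E|$.
\end{prop}

\begin{prop}\label{bodyprop}
Let $\Ga$ be a normalized strip, and suppose that \eqref{four} holds with $0<l\le L\le1$ and $V>0$. Then there are a symmetric convex body $T$ with $|T|\lesssim V$ and a set $\Om\subset R$ with $|\Om|\gtrsim L$ such that
$$|\{z'\in R:\Ga(z')-\Ga(z)\in T\}|\gtrsim l\qquad\text{for all }z\in\Om .$$
\end{prop}

These will be proved in Sections \ref{lower} and \ref{body}.

\subsection{Selection of a strip, and proof of Proposition \ref{poly}}
Fix an integer $k>2/\ve$, and let $\W$ be the measure $1_Qw\,du$. Since $w\le|E|$, the ratio $\W(\Sigma)/|\Sigma|^\ve$ is bounded as $\Sigma$ runs over the strips of degree $k$. Choose $\Sigma_0$ for which it is at least half its supremum, and write $\W(\Sigma_0)=\theta_0I$.

Comparison with the strip $Q$ gives $\theta_0\ge|\Sigma_0|^\ve/2$, and $w\le|E|$ gives $|\Sigma_0|\ge\theta_0\beta$. As $\beta\le1$, it follows that $\theta_0\gtrsim\beta^{2\ve}$.

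Parametrize $\Sigma_0$ by $u(s,v)=(b_0+b_1s,\psi(s)+\de v)$, $(s,v)\in R$. If $\|\psi''\|<\de$, replace $\psi$ by $\psi+2\de s^2$ and $\de$ by $3\de$. The new strip contains the old one and has three times its area. In either case we now have $\|\psi''\|\ge\de$, and
$$\W(\Sigma)\le6\,(|\Sigma|/|\Sigma_0|)^\ve\,\W(\Sigma_0)$$
for all strips $\Sigma$ of degree $k$. Strips of degree $k$ in the $(s,v)$-plane are mapped to strips of degree $k$. So Lemma \ref{broad} applies to the pull-back of $\W/\W(\Sigma_0)$ to $R$.

Let $u^Q$ be the center of $Q$. Apply the lemma to the seven polynomials
$$u_1-u^Q_1,\quad u_2-u^Q_2,\quad\psi'',\quad D_1,\ D_2,\ D_3,\ D_4,$$
where the $D_i$ are formed with $\Ga=(u,\phi(u))$. On a set carrying more than half of the mass, each of them satisfies $|f|\ge c\|f\|$. Since $\W$ lives on $Q$, the first two have norm at most a constant times the side of $Q$.

Divide $R$ into $O(1)$ equal squares. If these are small enough, one of them, $R'$, has the following properties:
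\begin{itemize}
\item $|f|\sim\|f\|$ on $R'$ for all seven polynomials;
\item the strip $\Sigma=u(R')$ is contained in $3Q$;
\item $\W(\Sigma)\gtrsim\beta^{2\ve}I$.
\end{itemize}
Rescale $R'$ to $R$. In the new parameters we have $|\psi''|\sim\|\psi''\|\gtrsim\de$. Apply an affine map of the $u$-plane which turns $u_1$ into $s$, removes the affine part of $\psi$, and divides the second coordinate by $\max\{\|\psi''\|,\de\}$. The result is a regular normalized strip.

Define $l\le L\le1$ by $|\Sigma|^{-1}\int_\Sigma w=l|F|=L|E|$. These numbers, and all ratios of volumes, are unchanged by affine maps of $\R^3$. We have
$$l|\Sigma|\gtrsim\beta^{2\ve}\alpha,\qquad L|\Sigma|\gtrsim\beta^{2\ve}\beta .$$
Propositions \ref{lowerprop} and \ref{bodyprop} now give the body $T$.

Since $l\le L$, the inequalities \eqref{four} remain true when $l$ and $L$ are both replaced by $(lL)^{1/2}$ and $V$ by $V(L/l)^{1/2}=C(|E||F|)^{1/2}$. A second application of Proposition \ref{bodyprop} gives $T_0$. \qed

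\section{Four lower bounds on a regular strip}\label{lower}

For a normalized strip put $X(s)=(1,\psi'(s))$, $N=(0,1)$ and $\Phi=\phi\circ u$. Let $G=(G_1,G_2)$ and $H$ be the gradient and the Hessian of $\phi$ at $u(z)$, and let
$$h_{11}=HX\cdot X,\qquad h_{12}=HX\cdot N,\qquad h_{22}=HN\cdot N .$$
Then $G_s=HX$, $G_v=\de HN$, $n=\de(-G,1)$ and $\Phi_{ss}=h_{11}+\psi''G_2$. Consequently,
\begin{equation}\label{Ds}
\begin{aligned}
D_1&=-\de h_{11}, &\quad D_2&=\psi''\Phi_{sss}-\psi'''\Phi_{ss},\\
D_3&=\de^3\det(G_s,G_v)=\de^4\det H, & D_4&=\de^3\det(G_s,G_{ss}).
\end{aligned}
\end{equation}

We now prove Proposition \ref{lowerprop}. The points $y\in E$ for which $\{z':y+\Ga(z')\in F\}$ has measure less than $L/2$ account for at most half of the integral. Hence there are $x_0\in F$, a set $\Om\subset R$ with $|\Om|\ge l/2$, and sets $\Om(z)\subset R$ with $|\Om(z)|\ge L/2$, such that
\begin{equation}\label{tower}
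x_0-\Ga(z)+\Ga(z')\in F\qquad\text{for }z\in\Om,\ z'\in\Om(z).
\end{equation}

\subsection{The normal curvature}
Let $A=\|h_{11}\|$, which we may assume to be positive, and put $\Delta=G(z')-G(z)$. If we freeze $v$, the map \eqref{tower} of the other three variables has Jacobian of modulus $|n(z')\cdot\Ga_s(z)|=\de|\Delta\cdot X(s)|$. If we freeze $v'$, it has Jacobian of modulus $\de|\Delta\cdot X(s')|$. Apply \eqref{bezout} and average over the frozen variable:
$$|F|\gtrsim\de\int_\Om\int_{\Om(z)}J\,dz'dz,\qquad J=|\Delta\cdot X(s)|+|\Delta\cdot X(s')| .$$
Since $|\psi''|\sim1$, we have $J\gtrsim|s-s'||\Delta_2|$.

Fix $z$ and $v'$, let $t>0$ be a small constant, and consider the $s'$ with $J\le t^2AL$ and $|s-s'|\ge tL$. For these, $|\Delta_2|\lesssim tA$. The polynomial $g(s')=\Delta\cdot X(s')$ therefore satisfies
$$|g|\le t^2AL,\qquad|g'|=|h_{11}(z')+\psi''(s')\Delta_2|\gtrsim A$$
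at these points, so they form a set of length $O(t^2L)$.

Thus, for small $t$, we have $J\ge t^2AL$ on at least half of $\Om(z)$. This gives $|F|\gtrsim\de A\,lL^2$. Since $|E|=|F|\,l/L$, we obtain $|E|\gtrsim\|D_1\|\,l^2L$.

\subsection{The torsion}
Apply the $L^{3/2}\to L^2$ bound for \eqref{curve} to the curves $\Ga(\cdot,v)$, and integrate in $v$. We get
$$\|D_2\|^{1/6}\,(l|F|\,L|E|)^{1/2}\lesssim|E|^{2/3}|F|^{1/2},$$
that is, $|E|\gtrsim\|D_2\|\,l^3L^3$.

\subsection{The Gauss map}
For $z\in\Om$ and $z',z''\in\Om(z)$, the point
$$\big(x_0-\Ga(z)+\Ga(z'),\ x_0-\Ga(z)+\Ga(z'')\big)$$
lies in $F\times F$. The Jacobian of this map of six variables has modulus
$$\de^3\,|\det(G(z')-G(z),G(z'')-G(z))| .$$
To see this, use the coordinates $u,u',u''$ and differentiate in $u$ with $u'-u$ and $u''-u$ held fixed. By \eqref{bezout}, Lemma \ref{gauss} and \eqref{Ds},
$$|F|^2\gtrsim l\,\big(\|D_3\|L^3+\|D_4\|L^5\big).$$
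Multiplying by $l^2/L^2$ gives the last two inequalities in \eqref{four}. \qed

\section{Construction of the test body}\label{body}

In this section we prove Proposition \ref{bodyprop}.

\subsection{Preliminary reductions}
Put $\Lambda=\max\{L,\de^{1/2}\}$ and restrict to $|s|\le\Lambda$. The substitution $s=\Lambda\tilde s$ multiplies $D_1,\dots,D_4$ by $\Lambda^3,\Lambda^6,\Lambda^4,\Lambda^6$, respectively. Dividing $u_1$ by $\Lambda$ and $u_2$ by $\Lambda^2$, we get a normalized strip of width $\de/\Lambda^2$. It satisfies \eqref{four} with $l/\Lambda$, $L/\Lambda$, $V/\Lambda^3$, and the conclusion for it implies the conclusion for $\Ga$. So we may assume that
$$L=1\qquad\text{or}\qquad\de=1 .$$

We put $\rho=V/(l\de)$ and
\begin{gather*}
A=\|h_{11}\|,\qquad B=\|h_{12}\|,\qquad\tau=\|D_2\|,\\
\kappa=\|\det H\|,\qquad\Theta=\|\det(G_s,G_{ss})\| .
\end{gather*}
Then \eqref{four} reads
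\begin{equation}\label{hyp}
AlL\le\rho,\qquad\tau l^2L^3\le\de\rho,\qquad\kappa\de^2lL\le\rho^2,\qquad\Theta\de\,lL^3\le\rho^2 .
\end{equation}
Differentiating $h_{11}=G_s\cdot X$, $h_{12}=G_s\cdot N$ and $\de h_{12}=G_v\cdot X$, we find
\begin{align*}
\de\psi''h_{22}&=\de\,\partial_sh_{12}-\partial_vh_{11},\\
\det(G_s,G_{ss})&=h_{11}\partial_sh_{12}-h_{12}\partial_sh_{11}+\psi''h_{12}^2 .
\end{align*}
Since $|\psi''|\sim1$, these imply
\begin{equation}\label{rel}
\de\|h_{22}\|\lesssim A+B,\qquad B^2\lesssim\Theta+A^2 .
\end{equation}
If $A+B=0$, then $\phi$ is affine and a thin slab serves as $T$. Otherwise, after dividing $\phi$, $V$ and $\rho$ by $A+B$, we may assume that $A+B=1$. Then
$$\|G_s\|\sim1,\qquad\|G_v\|\lesssim1,\qquad\Theta+\de\kappa\lesssim1 .$$

For symmetric convex sets $K,P\subset\R^2$ write $[K,P]=\sup\{\xi\cdot w:\xi\in K,\ w\in P\}$.

\begin{lemma}\label{flat}
Let $P\subset\R^2$ be a symmetric convex body and $K\subset\R^2$ a compact symmetric convex set. Let $\Om'\subset\R^2$ satisfy $|\Om'|\gtrsim L\de$ and $\Om'+P\subset u(R)$, and suppose that $\nabla\phi\in\xi_0+K$ on $\Om'+P$. If
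\begin{equation}\label{three}
l\de\lesssim|P|,\qquad l\de\,[K,P]\lesssim\rho|P|,\qquad l\de\,|K|\lesssim\rho^2,
\end{equation}
then the conclusion of Proposition \ref{bodyprop} holds.
\end{lemma}

\begin{proof}
Let $P'=\{w\in P:|\xi\cdot w|\le\rho\text{ for all }\xi\in K\}$. Choose dual linear coordinates for $w$ and $\xi$ in which $P$ is comparable to the unit disc and $K$ to an ellipse with semi-axes $k_1\ge k_2\ge0$. Then $k_1\sim[K,P]$ and $k_1k_2\sim|K||P|$, and
$$\frac{|P'|}{|P|}\sim\min\Big\{1,\frac\rho{k_1}\Big\}\min\Big\{1,\frac\rho{k_2}\Big\}=\min\Big\{1,\frac\rho{k_1},\frac{\rho^2}{k_1k_2}\Big\}.$$
So $|P'|\gtrsim l\de$. Shrink $P'$ until $|P'|\sim l\de$, and put
$$T=\{(w,t):w\in P',\ |t-\xi_0\cdot w|\le\rho\}.$$
Then $|T|\sim V$. By the mean value theorem, $(w,\phi(u+w)-\phi(u))\in T$ for $u\in\Om'$ and $w\in P'$. Since $du$ is comparable to $\de\,dz$, the lemma follows.
\end{proof}

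\subsection{The case $L=1$, $l\ge\de$}
Here the strip behaves like a space curve. Subtract a linear function from $\phi$ so that $\Phi_s(0,0)=\Phi_{ss}(0,0)=0$. By \eqref{Ds},
$$\partial_s(\Phi_{ss}/\psi'')=D_2/(\psi'')^2,$$
so $|\Phi_s|+|\Phi_{ss}|\lesssim\tau$ on the line $v=0$.

The identity $G_2=(\Phi_{ss}-h_{11})/\psi''$ shows that $|G_2|\lesssim\tau+A$ on this line. Differentiating the identity in $s$ gives $B\lesssim\tau+A$. As $\partial_vG_2=\de h_{22}$, it follows from \eqref{rel} that $|\Phi_v|=\de|G_2|\lesssim\de(\tau+A)$ on $R$.

Thus, whenever $|s-s'|\le l$,
$$\Ga(z')-\Ga(z)=\big(O(l),\,O(l),\,O(l\tau+\de A)\big).$$
By \eqref{hyp}, $l\tau+\de A\le2\de\rho/l$. So we may take $\Om=R$ and let $T$ be a box with sides $Cl$, $Cl$, $C\de\rho/l$. Its volume is $O(V)$.

\subsection{The case $L=1$, $l\le\de$}
Choose $z_0\in R/2$ with $|G_s(z_0)|\gtrsim1$. Write $G-G(z_0)=(\xi,\eta)$ in orthonormal coordinates whose first axis is parallel to $G_s(z_0)$. All derivatives of $G$ are bounded, so $(\xi,v)$ are coordinates on a neighborhood of $z_0$ of fixed size. There $\eta=g(\xi,v)$, where $g$ and $g_\xi$ vanish at the base point and
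$$g_v=\det(G_s,G_v)/\xi_s,\qquad g_{\xi\xi}=\det(G_s,G_{ss})/\xi_s^3 .$$
Hence, on a square $R_0$ of fixed size centered at $z_0$, the map $G-G(z_0)$ takes values in a rectangle $K$ with sides $O(1)$ and $O(\Theta+\de\kappa)$.

Let $\Om'$ be the image under $u$ of the concentric half of $R_0$, and let $P$ be a disc of radius $c\de$. Then $\Om'+P\subset u(R_0)$.

The first condition in \eqref{three} holds because $l\le\de$, and the third follows from \eqref{hyp}. Since $[K,P]\lesssim\de$, the second asks for $l\lesssim\rho$. Now $1=A+B\lesssim A+\Theta^{1/2}$ by \eqref{rel}, and therefore
$$l\lesssim Al+(\Theta l\de)^{1/2}\le2\rho .$$

\subsection{The case $\de=1$}
Now $\|H\|\lesssim1$ by \eqref{rel}, and $u(R)$ contains a disc of fixed radius about each point of $u(R/2)$. On such a disc, all derivatives of $\phi$ of order at least two are bounded.

Suppose first that $A\le c_1$, with $c_1$ small. Then $\kappa\ge B^2-A\|h_{22}\|\gtrsim1$, so $\rho\gtrsim(lL)^{1/2}\ge l$. Let $P=\Om'$ be the disc of radius $cL^{1/2}$ about $0$, and let $K$ be a disc of radius $CL^{1/2}$. Then \eqref{three} holds.

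Suppose now that $A\ge c_1$, so that $lL\lesssim\rho$. Choose $z_0=(s_0,v_0)\in R/2$ with $|h_{11}(z_0)|\gtrsim1$. Use affine coordinates $w=(w_1,w_2)$ centered at $u(z_0)$, whose basis vectors are the values of $X$ and $N-(h_{12}/h_{11})X$ at $z_0$. This change of coordinates is bounded and has determinant one. After subtracting a linear function from $\phi$, we have
$$\nabla\phi(0)=0,\qquad\partial_1\partial_2\phi(0)=0,\qquad|\partial_1^2\phi(0)|\sim1 .$$

We perform a partial Legendre transform. On a fixed neighborhood of $0$, take $\xi=\partial_1\phi$ and $w_2$ as coordinates, and write $w_1=f(\xi,w_2)$ and $\partial_2\phi=g(\xi,w_2)$. Then
$$|f_\xi|\sim1,\qquad f_{w_2}=-g_\xi=-\frac{\partial_1\partial_2\phi}{\partial_1^2\phi},\qquad g_{w_2}=\frac{\det H}{\partial_1^2\phi}.$$
The polynomial $\det H$ and its gradient are $O(\kappa)$. Hence $g_{w_2}$ and $f_{w_2w_2}=-g_{w_2\xi}$ are $O(\kappa)$. Since $f$ and $f_{w_2}$ vanish at $0$, we obtain
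\begin{equation}\label{xi}
|\partial_1\phi(w)|\lesssim|w_1|+\kappa w_2^2 .
\end{equation}

The curve $s\mapsto u(s,v_0)$ is tangent to the $w_1$-axis at $0$. It can be parametrized by $\xi$, and $|w_2|\lesssim|\xi|$ along it. Its image under $\nabla\phi$ is the graph of a function $\gamma(\xi)$ with
$$\gamma(0)=\gamma'(0)=0,\qquad|\gamma''|=|\det(G_s,G_{ss})|/|\xi_s|^3\lesssim\Theta .$$
Comparing a point $(\xi,w_2)$ with the point of this curve that has the same $\xi$, we get
\begin{equation}\label{eta}
|\partial_2\phi(w)|\lesssim\Theta\xi^2+\kappa(|w_2|+|\xi|).
\end{equation}

Put
$$\lambda_1=\max\{L,L^{1/2}\kappa^{1/4}\},\qquad\lambda_2=L/\lambda_1\le1 .$$
Then $\kappa^{1/2}\lambda_2\le\lambda_1\lesssim\lambda_2$. Let $P=\Om'=c\,([-\lambda_1,\lambda_1]\times[-\lambda_2,\lambda_2])$. By \eqref{xi} and \eqref{eta}, $\nabla\phi$ maps $2P$ into a rectangle $K$ with sides $O(\lambda_1)$ and $O(\Theta\lambda_1^2+\kappa\lambda_2)$.

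It remains to check \eqref{three}. First, $|P|\sim L\ge l$. Second,
$$[K,P]\lesssim\lambda_1^2\le L(L+\kappa^{1/2}),\qquad l(L+\kappa^{1/2})\le lL+(\kappa lL)^{1/2}\lesssim\rho .$$
Third, $|K|\lesssim\Theta\lambda_1^3+\kappa L$. If $\lambda_1\ne L$, then $L<\kappa^{1/2}$, and so $\Theta\lambda_1^3\lesssim L^{3/2}\kappa^{3/4}\le\kappa L$. In both cases \eqref{hyp} gives
$$l|K|\lesssim\Theta lL^3+\kappa lL\le2\rho^2 .$$
This completes the proof of Proposition \ref{bodyprop}, and hence of Proposition \ref{poly}. \qed

\section{Conclusion of the proof of Theorem \ref{inverse}}\label{concl}

Put $\nu=\chi\sigma$. By a partition of unity and a rotation, we may assume that $\nu$ is supported in a compact part of the graph of a smooth function $\phi$, and that this graph lies in $U$. We may also assume that $\nu$ has mass at most one, so that $\alpha\le\beta\le1$, and that $\ve<1/2$.

Since $U$ is of finite type, $|\hat\nu(\xi)|\lesssim(1+|\xi|)^{-b}$ for some $0<b\le1$ \cite[Ch.~VIII, \S3.2]{St}. Let $\varphi_h\ge0$ be a standard mollifier at scale $h$. By Plancherel's theorem,
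$$|\langle(\nu-\nu*\varphi_h)*1_E,1_F\rangle|\lesssim h^b(|E||F|)^{1/2}\le h^bI/\alpha .$$
Hence
\begin{equation}\label{moll}
\langle\nu*\varphi_h*1_E,1_F\rangle\ge I/2\qquad\text{for }h\le h_0:=(c\alpha)^{1/b}.
\end{equation}
For $h=h_0$ the left side is $O(h_0^{-3}|E||F|)$, so $|E|\gtrsim\alpha h_0^3$. From now on let $h=\alpha h_0^3$. This is a constant times a fixed power of $\alpha$, and $h\lesssim|E|$.

Divide the plane into squares $Q$ of side $c\alpha^\ve$. For one of them, the part $\nu_Q$ of $\nu$ over $Q$ contributes $\gtrsim\alpha^{2\ve}I$ to \eqref{moll}. Let $\tilde\phi$ be a Taylor polynomial of $\phi$ at the center of $Q$, with $|\phi-\tilde\phi|\lesssim h$ on $3Q$. Its degree can be bounded in terms of $\ve$ and $b$.

Let $\tilde\nu_Q$ be the image of Lebesgue measure on $Q$ under $u\mapsto(u,\tilde\phi(u))$. Then
$$\nu_Q*\varphi_h\lesssim\tilde\nu_Q*h^{-3}1_{B(0,Ch)} .$$
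So some translate $E'$ of $E$ satisfies $\langle\tilde\nu_Q*1_{E'},1_F\rangle\gtrsim\alpha^{2\ve}I$. Proposition \ref{poly} gives bodies $T,T_0$ for the graph of $\tilde\phi$, with a total loss of at most $C\alpha^{-6\ve}$ in the lower bounds.

To return to $\phi$, replace $T$ by $(T\cap B(0,C))+B(0,Ch)$, and likewise for $T_0$. If two points of the graph of $\tilde\phi$ over $3Q$ differ by an element of the old body, then the corresponding points of $S$ differ by an element of the new one. By convexity, the volumes increase by at most $O(h)=O(|E|)$. John's theorem lets us enlarge both bodies to ellipsoids of comparable volume. Renaming $\ve$, we obtain \eqref{inv1} and \eqref{inv2}. \qed

\section{Proofs of Theorem \ref{main} and its corollaries}\label{last}

\subsection{Proof of Theorem \ref{main} (b)}
We may assume that $\chi\ge0$. By Section \ref{nec}, $U$ is of finite type. Let $I,\alpha,\beta$ be as in Theorem \ref{inverse}.

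If $|E|\le|F|$, then \eqref{inv1} and \eqref{test} give $\alpha^{q\ve}\alpha^{q-1}\beta\lesssim|E|^{q/p-1}$. As $\beta\lesssim1$, this implies
\begin{equation}\label{rwt}
I\lesssim(\alpha\beta)^{-\ve}|E|^{1/p}|F|^{1-1/q}.
\end{equation}
If $|F|\le|E|$, apply this to the pair $(-F,-E)$, which has the same $I$. Since $1/p\ge1-1/q$, we have
$$|F|^{1/p}|E|^{1-1/q}\le|E|^{1/p}|F|^{1-1/q},$$
and so \eqref{rwt} holds for all $E$ and $F$.

Because $\alpha\beta=I^2/(|E||F|)$, the estimate \eqref{rwt} is the restricted weak type inequality at the point
$$\Big(\frac{1/p+\ve}{1+2\ve},\ \frac{1/q+\ve}{1+2\ve}\Big),$$
which tends to $(1/p,1/q)$ as $\ve\to0$. Marcinkiewicz interpolation with the trivial bounds on the diagonal finishes the proof. \qed

\subsection{Proof of Corollary \ref{dual}}
By Section \ref{nec}, the supremum is at most $a(x^0)$. Conversely, assume \eqref{oberlin} with $a>0$. Then $U$ is of finite type, and \eqref{inv2} gives
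$$\alpha^\ve(\alpha\beta)^{1/2}\lesssim(|E||F|)^{a/2}$$
for $|E|\le|F|$. This is \eqref{rwt} with $1/p=(1+a)/2$ and $q=p'$, and we conclude as before. \qed

\subsection{Proof of Corollary \ref{polygon}}
Here $U=S$, which is of finite type, and we may take $\chi=1$. Cover $S$ by finitely many analytic graphs $\Ga_j$ over closed squares of side at most one. For $Z\subset S$ put
$$m(Z)=\max_j\,\sup_{r>0}\ r\,\big|\{u_1:|\{u_2:\Ga_j(u)\in Z\}|\ge r\}\big| .$$
Integration in $r$ gives $m(Z)\lesssim\sigma(Z)\lesssim m(Z)^{1-\ve}$ for every $\ve>0$.

Let $\mathcal A$ be the set of $(\alpha,\beta,V)\in(0,1]^3$ for which some ellipsoid $T$ of volume $V$ satisfies
$$m\{x\in S:m(S\cap(x+T))\ge\alpha\}\ge\beta .$$
In a globally subanalytic family of subsets of the line, each member is a union of boundedly many intervals and points \cite{vdD}. So $m$ is definable in such families, and $\mathcal A$ is subanalytic. Consider the condition
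\begin{equation}\label{onA}
\alpha^{1-1/q}\beta^{1/q}\lesssim V^{1/p-1/q}\qquad\text{on }\mathcal A .
\end{equation}

In the region \eqref{region}, condition \eqref{test} implies \eqref{onA}, by Chebyshev's inequality. Conversely, \eqref{onA} and \eqref{inv1} imply \eqref{rwt} for every $\ve>0$ and $|E|\le|F|$; the case $|E|\gtrsim1$ is trivial. The exponents then lie in the closure of $\T(S)$.

By the uniformization theorem and the normal crossings theorem \cite[Theorem 0.1 and Corollary 4.9]{BM}, $\overline{\mathcal A}$ is covered by the images of finitely many analytic maps from small cubes about the origin into $\overline{\mathcal A}$. Each component of these maps is either zero or a monomial times a non-vanishing function. Maps with a zero component can be discarded. Comparing exponents, we see that \eqref{onA} is equivalent to finitely many non-strict linear inequalities in $(1/p,1/q)$ with integer coefficients. Together with the symmetry and convexity of $\T(S)$, this proves the corollary. \qed

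\end{document}
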